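# Beating 5/2 for the min–max multiple traveling salesman problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the min–max $k$-TSP, $k$ vehicles based at one depot must visit all points of a metric space, and the longest tour is to be minimized. Frederickson, Hecht and Kim gave a $(5/2-1/k)$-approximation in 1978. We give a deterministic algorithm with ratio $\min\{16/7,\ 9/4+3/k\}$. It applies the recent matroid-parity construction of Zhao and Xiao to nonlinearly transformed distances and cuts the resulting walk with a new splitting lemma. Related arguments improve the ratio for single-root min–max tree cover from 3 to 16/7, and for the unit-demand capacitated minimum spanning tree from 3 to 2.

## 1. Introduction

Let $c$ be a metric on $V\cup\{r\}$, where $r$ is the depot and $V$ is a set of $N$ clients. A *tour* is a closed walk from $r$. The **min–max $k$-TSP** asks for at most $k$ tours that together visit all clients and minimize the length of the longest tour. The number $k$ is part of the input.

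### Previous results

Frederickson, Hecht and Kim [FHK] cut an $\alpha$-approximate TSP tour into $k$ pieces and obtain the ratio $\alpha+1-1/k$. With the Christofides–Serdyukov algorithm, this is $5/2-1/k$. To our knowledge, the only later improvement in general metrics is the one of order $10^{-34}$ inherited from the TSP [KKO, GKL]. Recent work on vehicles of different speeds [Li] still quotes $\alpha+1-1/k$ for equal speeds.

We also treat two tree problems on the same metric.

- **Single-root min–max tree cover.** Cover $V$ by at most $k$ possibly overlapping trees, each containing $r$, and minimize the length of the longest. The best ratio we know of for general $k$ is Nagamochi's $3-2/(k+1)$ [Nag].
- **Capacitated minimum spanning tree (CMST).** Given an integer $Q$ and demands $q_v\in(0,Q]$, find a shortest spanning tree $T$ of $V\cup\{r\}$ such that each component of $T-r$ has demand at most $Q$. Altinkemer and Gavish [AG] obtained ratio $3-2/Q$ for unit demands and 4 in general. Jothi and Raghavachari [JR] improved these in geometric settings. We know of no better constants than 3 and 4 in general metrics.

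### New results

**Theorem 1.** The min–max $k$-TSP has a deterministic polynomial-time algorithm with approximation ratio
$$\min\{16/7,\ 9/4+3/k\}.$$

Since $16/7<2.286$, this improves on [FHK] for every $k\ge5$.

**Theorem 2.** There are deterministic polynomial-time algorithms with

(a) ratio $16/7$ for single-root min–max tree cover;

(b) ratio 2 for unit-demand CMST, and ratio 3 for CMST with arbitrary demands.

### Approach

Zhao and Xiao [ZX] use matroid parity to compute a TSP tour of length at most
$$\sum_j\Bigl(2c(T_j)-2\max_{v\in T_j}c(r,v)\Bigr)$$
for every family of tours $T_j$ that partitions the clients. In capacitated routing, the subtracted terms pay for the returns to the depot. That paper and its follow-up [Wang] do not treat min–max objectives.

Substituting this tour into the analysis of [FHK] does not beat $5/2$. The saving depends on how far the *optimal* tours go from the depot, whereas the cost depends on where *our* tour is cut. The cuts may be much farther out than most optimal tours go.

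We therefore change the distances so that travel far from the depot counts more, and prove two facts with the optimum scaled to 1:

1. Any walk of transformed length at most $k$ can be split into $k$ tours of true length at most $16/7$.
2. Each optimal tour contributes at most 1 to the Zhao–Xiao bound in the transformed distances.

### Conventions and tools

We assume that distances between distinct points are positive integers and that $k\le N$. We write $x^+=\max\{x,0\}$ and $[n]=\{1,\dots,n\}$.

We use two published results. Each solves the stated problem in deterministic polynomial time for rational weights of either sign.

- **Weighted graphic matroid parity** [IK]. The edges of a multigraph are partitioned into weighted pairs, called *lines*. Find a minimum-weight set of lines whose union is a spanning tree of every component, if such a set exists.
- **Weighted matroid intersection** [Edm]. Find a minimum-weight common base of two matroids, if one exists.

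Everything else is proved below.

## 2. A splitting lemma

A **chain** is a sequence of items $1,\dots,n$ with *heights* $h_i\in(0,1]$ and *overlaps* $o_1,\dots,o_{n-1}$ satisfying
$$0\le o_i\le\min\{h_i,h_{i+1}\}.$$
In our application, a height is the length of a round trip to a client. An overlap is the amount saved by visiting two clients consecutively, as in Clarke and Wright [CW].

For a function $\varphi$ with $\varphi(0)=0$ and a set $S\subseteq[n]$, define
$$W_\varphi(S)=\sum_{i\in S}\varphi(h_i)-\sum_{i:\ i,\,i+1\in S}\varphi(o_i),\qquad W_\varphi=W_\varphi([n]).$$
This is linear in $\varphi$. The **size** of $S$ is $W_{\rm id}(S)$, where $\mathrm{id}(x)=x$. Let $\Lambda$ denote the size of $[n]$.

A nonempty subset $S$ is itself a chain. Items that were adjacent keep their overlap, and newly adjacent items get overlap 0. This does not change $W_\varphi(S')$ for any $S'\subseteq S$.

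**Lemma 3.** Let $H$ be the largest height in a chain.

(a) If $\varphi$ is nondecreasing on $[0,H]$, then $W_\varphi\ge\varphi(H)$.

(b) If $f$ is increasing, convex and differentiable, $f(0)=0$, and $\Lambda\le1$, then
$$W_f\le f(H)+f'(H)(1-H).$$

*Proof.* (a) Let $h_p=H$. Then
$$W_\varphi=\varphi(H)+\sum_{i<p}\bigl(\varphi(h_i)-\varphi(o_i)\bigr)+\sum_{i>p}\bigl(\varphi(h_i)-\varphi(o_{i-1})\bigr),$$
and every term of the two sums is nonnegative.

(b) The function $\psi(x)=f'(H)x-f(x)$ is nondecreasing on $[0,H]$. By (a), $f'(H)\Lambda-W_f\ge f'(H)H-f(H)$. Now use $\Lambda\le1$. ∎

### Interval layout

Represent item $i$ by the interval $I_i=[a_i,b_i]$, where
$$a_1=0,\qquad b_i=a_i+h_i,\qquad a_{i+1}=b_i-o_i\quad(i<n).$$
Then $b_n=\Lambda$. Given a *period* $\Pi\ge\Lambda$, extend the layout to all $i\in\mathbb Z$ by $I_{i+n}=I_i+\Pi$. Put $o_n=0$, and extend $h_i$ and $o_i$ periodically.

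Both endpoint sequences are nondecreasing. For $i\not\equiv0\pmod n$, the interval $O_i=I_i\cap I_{i+1}$ has length $o_i$. We define $O_i$ only for these indices.

**Lemma 4.** Let $\Lambda>B$, and let $J$ be an interval of length $B$. The indices $i\in\mathbb Z$ with $I_i\subseteq J$ form a possibly empty range of fewer than $n$ consecutive integers. Their residues modulo $n$ form a set $S(J)\subseteq[n]$ of size at most $B$.

*Proof.* The indices are consecutive because the endpoints are monotone. For any $p\le q$,
$$b_q-a_p\ \ge\ \sum_{i=p}^q h_i-\sum_{i=p}^{q-1}o_i .$$
For $n$ consecutive indices, the right side is $\Lambda+o_{p-1}>B$, so their intervals do not all fit in $J$. For fewer than $n$ indices, the right side is exactly the size of their set of residues. ∎

For $B\ge2$, define
$$g_B(x)=\frac{x}{B-x}\qquad(0\le x\le1).$$

**Lemma 5 (splitting).** Every chain can be covered, in polynomial time, by at most $\lceil W_{g_B}\rceil$ sets of size at most $B$.

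*Proof.* Write $g=g_B$. By Lemma 3(a), $W_g>0$, so the claim holds if $\Lambda\le B$.

Suppose that $\Lambda>B$. By induction on $n$, it suffices to find a nonempty set $S$ of size at most $B$ such that
$$W_g([n]\setminus S)\le W_g-1. \tag{1}$$

Use the layout with period $\Pi=\Lambda$. For the window $J_s=[s,s+B]$, put
$$G(s)=\sum_{i\in\mathbb Z:\ I_i\subseteq J_s}g(h_i)\ -\sum_{i\in\mathbb Z:\ O_i\subseteq J_s}g(o_i).$$
A fixed interval of length $x$ lies in $J_s$ for a set of real numbers $s$ of measure $B-x$. Since $(B-x)g(x)=x$, periodicity gives
$$\int_0^\Lambda G(s)\,ds=\sum_{i=1}^n h_i-\sum_{i=1}^{n-1}o_i=\Lambda .$$
Hence $G(s)\ge1$ for some $s$.

For this $s$, the range $p,\dots,q$ of Lemma 4 is nonempty, and $S=S(J_s)$ has size at most $B$. The indices $p-1,\dots,q$ are distinct modulo $n$, so
$$W_g-W_g([n]\setminus S)=\sum_{i=p}^q g(h_i)-\sum_{i=p-1}^{q}g(o_i).$$
Every nonzero overlap in the last sum belongs to an interval $O_i$ contained in one of $I_p,\dots,I_q$, and hence in $J_s$. The right side is therefore at least $G(s)\ge1$, which proves (1).

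The algorithm finds such a set by trying all $O(n^2)$ cyclic ranges. ∎

## 3. The matroid-parity walk

Call a symmetric function $d$ on pairs from $V\cup\{r\}$ **admissible** if $d(v,v)=0$ and
$$d(u,v)\ge|d(r,u)-d(r,v)|\qquad\text{for all }u,v.$$
Then $d\ge0$, and every walk from $r$ to $v$ has $d$-length at least $d(r,v)$.

The next lemma and its construction are due to Zhao and Xiao [ZX]. We include the proof to show that it needs only admissibility, and not the triangle inequality.

**Lemma 6.** For rational admissible $d$, one can compute in polynomial time a closed walk $C$ from $r$ that visits all clients and satisfies
$$d(C)\le\sum_j\Bigl(2d(T_j)-2\max_{v\in T_j}d(r,v)\Bigr) \tag{2}$$
for every family of nonempty tours $T_j$ that together visit each client exactly once and have no intermediate depot visits.

*Proof.* Let $X$ contain two copies $v^-,v^+$ of each client $v$. Copies inherit their $d$-values, so $d(v^-,v^+)=0$. Build two vertex-disjoint multigraphs $G_1,G_2$, each on its own copy of $X\cup\{r\}$, from the following lines. Each line has its own two edges.

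| Line | Edges | Weight |
|---|---|---|
| client line, for distinct $x,y\in X$ | $xy$ in $G_1$ and $xy$ in $G_2$ | $2d(x,y)$ |
| depot line, for distinct $x,y\in X$ | $rx$ and $ry$ in $G_1$ | $2d(r,x)+2d(r,y)$ |
| marker line, for $v\in V$ | $rv^-$ and $rv^+$ in $G_2$ | $-2d(r,v)$ |

Call a set of lines *feasible* if its edges form a spanning tree in both graphs. Every feasible set has $2N$ lines. We compute one of minimum weight.

*Some feasible set has weight equal to the right side of (2).* In each $T_j$, replace every client by its two copies, visited consecutively. Choose a client $p$ of $T_j$ maximizing $d(r,p)$, and delete the edge $p^-p^+$. This leaves two paths from $r$, ending at $p^-$ and $p^+$.

Select the client lines of their non-depot edges, the depot line of their two depot edges, and the marker line of $p$. Over all $j$, the client edges form disjoint paths covering $X$. Each path is joined to $r$ exactly once in each graph, so the set is feasible. The tour $T_j$ contributes weight $2d(T_j)-2d(r,p)$.

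*Every feasible set yields a walk no longer than its weight.* Let $F$ be the forest on $X$ formed by the selected client lines. Each component of $F$ has exactly one selected edge to $r$ in $G_1$, and exactly one in $G_2$. Thus the selected marker lines pair up the components of $F$.

Take the spanning tree of $G_1$. For each selected marker line, add the zero-length edge $v^-v^+$. This edge closes a cycle through $r$ and the two paired components. These cycles are edge-disjoint. By admissibility, the cycle for $v$ has length at least $2d(r,v)$.

Double every edge outside the cycles. The resulting multigraph is connected and Eulerian. Its length is twice that of the tree minus the total length of the cycles, which is at most the weight of the selected lines. An Euler tour, with copies mapped back to clients, is the walk $C$. ∎

## 4. The ratio 16/7

### Guessing the optimum

We describe a test that takes an integer $L$ and either fails or returns at most $k$ tours of length at most $BL$ covering $V$. It will succeed whenever $L\ge\mathrm{OPT}$.

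Binary search between $0$ and $2\sum_v c(r,v)$ finds an $L$ at which the test succeeds while it fails at $L-1$. Then $L-1<\mathrm{OPT}$. Since $\mathrm{OPT}$ is an integer, $L\le\mathrm{OPT}$, and we have a $B$-approximation.

The test fails at once if $L<2\max_v c(r,v)$. Otherwise, divide all distances by $L$, so that $L=1$.

### Transformed distances

For $u,v\in V\cup\{r\}$, put
$$h_v=2c(r,v),\qquad o_{uv}=c(r,u)+c(r,v)-c(u,v).$$
The triangle inequality gives $0\le o_{uv}\le\min\{h_u,h_v\}\le1$. For an increasing function $f$ with $f(0)=0$, define
$$d_f(u,v)=\frac{f(h_u)+f(h_v)}2-f(o_{uv}).$$
Then $d_f(v,v)=0$, $d_f(r,v)=f(h_v)/2$, and $d_f(u,v)\ge|f(h_u)-f(h_v)|/2$. Hence $d_f$ is admissible. Also, $d_{\rm id}=c$.

A closed walk from $r$ defines a chain whose items are its client visits, in order. A visit to $v$ has height $h_v$. Consecutive visits to $u$ and $v$ have overlap $o_{uv}$ if the walk goes directly from $u$ to $v$, and overlap 0 if it passes through $r$. Summing the definition of $d_f$ along the walk gives two facts.

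- **(A)** The $d_f$-length of the walk is $W_f$.
- **(B)** Any set $S$ of items can be visited by one tour of $c$-length at most the size of $S$. Indeed, serve each maximal run of consecutive items in $S$ by a trip from the depot that follows the walk, and concatenate these trips.

**Lemma 7.** Let $f$ be increasing, convex and differentiable on $[0,1]$, with $f(0)=0$ and
$$f(H)+2f'(H)(1-H)\le1\qquad\text{for all }H\in[0,1]. \tag{3}$$
If $\mathrm{OPT}\le1$, then the right side of (2), for $d=d_f$ and the tours of an optimal solution, is at most $k$.

*Proof.* Shortcut the optimal tours and discard the empty ones, so that they are as in Lemma 6. The chain of a tour $T_j$ has size $c(T_j)\le1$. Let $H$ be its largest height. By (A) and Lemma 3(b),
$$2d_f(T_j)-2\max_{v\in T_j}d_f(r,v)\le 2\bigl(f(H)+f'(H)(1-H)\bigr)-f(H)\le1 .$$
There are at most $k$ tours. ∎

### Choice of the function

The function $g_B$ is increasing and convex. With $z=B-H$, we have $g_B(H)=B/z-1$ and $g_B'(H)=B/z^2$. Therefore
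$$g_B(H)+2g_B'(H)(1-H)=\frac{3B}{z}-\frac{2B(B-1)}{z^2}-1. \tag{4}$$
For $B=16/7$, the right side equals
$$1-2\Bigl(1-\frac{12}{7z}\Bigr)^2\le1 .$$
Thus $g=g_{16/7}$ satisfies (3).

### The test

1. Compute the walk of Lemma 6 for $d_g$.
2. Apply Lemma 5 to its chain with $B=16/7$.
3. If there are at most $k$ sets, turn each into a tour by (B). Otherwise, fail.

If $\mathrm{OPT}\le1$, then (A) and Lemmas 6 and 7 give $W_g\le k$. Lemma 5 then produces at most $k$ sets, so the test succeeds. Every tour it returns has length at most $16/7$.

All numbers involved are rationals of polynomial bit length. This proves the ratio $16/7$ in Theorem 1. ∎

## 5. The ratio 9/4 + 3/k

Lemma 5 removes one window at a time. Removing many regularly spaced windows first gives a larger family of weight functions, at the price of one extra set. For $B\ge2$ and $\theta\in[0,1]$, define
$$g_{B,\theta}(x)=\frac{x}{B-\max\{x,\theta\}}.$$

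**Lemma 8.** Every chain can be covered, in polynomial time, by at most $\lceil W_{g_{B,\theta}}\rceil+1$ sets of size at most $B$.

*Proof.* We may assume that $\Lambda>B$. Put $P=B-\theta$ and $m=\lceil\Lambda/P\rceil$, and use the layout with period $\Pi=mP$. Choose $s$ uniformly in $[0,P)$, and consider the windows
$$J_j=[s+jP,\ s+jP+B],\qquad j\in\mathbb Z .$$
Since $S(J_{j+m})=S(J_j)$, these windows give at most $m$ different sets. By Lemma 4, each has size at most $B$. Let $R$ be the set of items they do not cover.

A fixed interval of length $x\le1$ lies in some window with probability $\min\{1,(B-x)/P\}$. It therefore lies in no window with probability $(x-\theta)^+/P$. If $O_i$ lies in no window, then both $i$ and $i+1$ belong to $R$. Consequently,
$$\mathbb E\,W_{g_B}(R)\le\sum_{i=1}^n g_B(h_i)\frac{(h_i-\theta)^+}{P}-\sum_{i=1}^{n-1}g_B(o_i)\frac{(o_i-\theta)^+}{P}.$$
Checking the cases $x\le\theta$ and $x>\theta$ gives
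$$g_B(x)\frac{(x-\theta)^+}{P}=g_{B,\theta}(x)-\frac xP .$$
Hence some $s$ satisfies $W_{g_B}(R)\le W_{g_{B,\theta}}-\Lambda/P$. The set $R$ changes at only $O(n)$ values of $s$, so we can find such an $s$ by enumeration.

Cover $R$ using Lemma 5. The total number of sets is at most
$$\lceil\Lambda/P\rceil+\lceil W_{g_{B,\theta}}-\Lambda/P\rceil\le\lceil W_{g_{B,\theta}}\rceil+1 .\qquad∎$$

For the rest of this section, let $\beta=9/4$ and
$$f(x)=\begin{cases}1-\sqrt{1-x},&0\le x\le3/4,\\[2pt] x/(\beta-x),&3/4\le x\le1.\end{cases}$$

**Lemma 9.** The function $f$ satisfies the hypotheses of Lemma 7. Moreover, there is a random variable $\Theta\in[0,3/4]$ such that $f(x)=\mathbb E\,g_{\beta,\Theta}(x)$ for all $x\in[0,1]$.

*Proof.* Both pieces of $f$ are increasing and convex, and both have value $1/2$ and derivative 1 at $x=3/4$. For $H\le3/4$, inequality (3) holds with equality. For $H\ge3/4$, put $z=\beta-H\le3/2$. By (4), the left side of (3) equals
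$$1-\frac{(3-2z)(15-8z)}{8z^2}\le1 .$$

For the second claim, let $t\in[0,3/4]$, write $u=\sqrt{1-t}\in[1/2,1]$, and put
$$D(t)=\frac{(\beta-t)^2}{2u(1+u)^2}=\frac{(5/4+u^2)^2}{2u(1+u)^2}.$$
Then $D>0$ and $D(3/4)=1$. Furthermore,
$$\frac{d\log D}{du}=\frac{4u}{5/4+u^2}-\frac1u-\frac2{1+u}\le\frac{16}9-1-1<0 .$$
Thus $D$ increases with $t$. It is the distribution function of a random variable $\Theta\in[0,3/4]$ with an atom at 0.

For $x\le3/4$,
$$\frac1{\beta-\max\{x,\Theta\}}=\frac23-\int_x^{3/4}\frac{\mathbf 1[\Theta\le t]}{(\beta-t)^2}\,dt .$$
The expectation of the integrand is
$$\frac{D(t)}{(\beta-t)^2}=\frac1{2u(1+u)^2}=\frac{d}{dt}\,\frac1{1+u}.$$
Therefore
$$\mathbb E\,g_{\beta,\Theta}(x)=\frac{x}{1+\sqrt{1-x}}=f(x).$$
For $x\ge3/4$, we always have $g_{\beta,\Theta}(x)=f(x)$. ∎

*Completion of the proof of Theorem 1.* Put $B=\beta+3/k$. We may assume that $k\ge16$, since otherwise $B>16/7$. As in Section 4, it suffices to give a test that succeeds when $\mathrm{OPT}\le1$.

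Run the construction of Lemma 6 for $d_f$, replacing each line weight by a rational approximation with error at most $1/(16N)$. Every feasible set has $2N$ lines, so the true weight of the computed set is within $1/4$ of the minimum. By the proof of Lemma 6, together with Lemmas 7 and 9, the chain of the resulting walk has $W_f\le k+1/4$.

By Lemma 9 and linearity, some $\theta\in[0,3/4]$ satisfies
$$W_{g_{\beta,\theta}}\le k+1/4 .$$
Between consecutive values among the heights and overlaps, the left side is affine in $1/(\beta-\theta)$. We can therefore find a minimizing $\theta$ among $0$, $3/4$, and the heights and overlaps between them.

The derivative of $B\,g_{B,\theta}(x)$ with respect to $x$ is $B/(B-\theta)$ for $x<\theta$, and $B^2/(B-x)^2$ for $x>\theta$. Both expressions are nonincreasing in $B$. Hence $\beta g_{\beta,\theta}-Bg_{B,\theta}$ is nondecreasing in $x$, and Lemma 3(a) gives
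$$W_{g_{B,\theta}}\le\frac{\beta}{B}\Bigl(k+\frac14\Bigr)\le k-1 .$$
The last inequality is equivalent to $9/16\le3/4-3/k$, which holds for $k\ge16$. Lemma 8 and (B) now give at most $k$ tours of length at most $B$. ∎

**Remark.** No other weight function takes this analysis below $9/4$. Any $f$ with $f(0)=0$ that satisfies (3) has $(1-f(x))/\sqrt{1-x}$ nondecreasing, so $f(x)<1/2$ for $x<3/4$. If $B<9/4$, take $n$ items of height $x\in(B/3,3/4)$ with zero overlaps. They need at least $n/2$ sets, but their weight is only $nf(x)$. This limits the analysis and is not a hardness result. We leave open whether ratio 2 is achievable.

## 6. The tree problems

We need a version of the Zhao–Xiao construction for open walks. Here matroid intersection suffices.

**Lemma 10.** For rational admissible $d$, one can compute in polynomial time walks starting at $r$ that together visit all clients and have total $d$-length at most
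$$\sum_j\Bigl(2d(T_j)-\max_{v\in T_j}d(r,v)\Bigr) \tag{5}$$
for every family of at most $N$ trees $T_j$ that contain $r$ and together cover $V$.

*Proof.* Let $X$ contain $N$ copies of each client. Each of the following elements has one edge in each of two multigraphs $G_1,G_2$ on $X\cup\{r\}$.

- For distinct $x,y\in X$, a *client element* has the edge $xy$ in both graphs and weight $2d(x,y)$.
- For $(x,y)\in X^2$, a *root element* has the edge $rx$ in $G_1$, the edge $ry$ in $G_2$, and weight $2d(r,x)-d(r,y)$.

Compute a minimum-weight common base of the two graphic matroids.

To bound its weight, place $T_j$ on the $j$-th copies. Attach each unused copy to a used copy of the same client by a zero-length edge. This gives a spanning tree of $X\cup\{r\}$. Select the client elements of its non-depot edges. For each component left by deleting $r$, also select the root element $(x,y)$, where $rx$ is its depot edge and $y$ maximizes $d(r,y)$ in the component. These elements form a common base of weight at most (5).

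Conversely, consider any common base. Each component of its client edges has exactly one depot edge $rx$ in $G_1$, and exactly one depot edge $ry$ in $G_2$. The component together with $rx$ is a tree $T$. Doubling the edges off its $r$–$y$ path gives a walk from $r$ to $y$ that covers $T$. By admissibility, this walk has length at most $2d(T)-d(r,y)$. These bounds sum to the weight of the base. ∎

Below, write $\rho_v=c(r,v)$.

### Proof of Theorem 2(a)

Guess the optimum as in Section 4, rejecting guesses below $\max_v\rho_v$, and scale the guess to 1. Let $g=g_{16/7}$, and define
$$d(u,v)=g(M)-g\bigl((M-c(u,v))^+\bigr),\qquad M=\max\{\rho_u,\rho_v\}.$$
We have $d(r,v)=g(\rho_v)$ and $(M-c(u,v))^+\le\min\{\rho_u,\rho_v\}$. Hence $d$ is admissible.

Let $T$ be a tree containing $r$ with $c(T)\le1$, and let $H=\max_{v\in T}\rho_v$. The function $\psi(x)=g'(H)x-g(x)$ is nondecreasing on $[0,H]$. For each edge $uv$ of $T$,
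$$g'(H)c(u,v)-d(u,v)\ge\psi(M)-\psi\bigl((M-c(u,v))^+\bigr)\ge|\psi(\rho_u)-\psi(\rho_v)| .$$
Sum over $T$. The path from $r$ to a farthest vertex contributes at least $\psi(H)$ to the right side. Thus
$$d(T)\le g(H)+g'(H)(1-H).$$
By (3), $2d(T)-g(H)\le1$. If $\mathrm{OPT}\le1$, Lemma 10 therefore gives walks of total $d$-length at most $k$.

List their client visits, walk after walk, as a chain. A visit to $v$ has height $\rho_v$. Its overlap with the preceding item is $(\rho_v-c(u,v))^+$ if the walk enters it from a client $u$, and 0 otherwise. This overlap is at most both adjacent heights.

Put $o_0=0$. By convexity, $x\mapsto g(x)-g((x-t)^+)$ is nondecreasing for every $t\ge0$. Hence $g(h_i)-g(o_{i-1})$ is at most the $d$-length of the step entering item $i$. Summing gives $W_g\le k$. Lemma 5 covers the chain by at most $k$ sets of size at most $16/7$.

For each such set $S$, join an item to its predecessor if that predecessor is in $S$ and their overlap is positive. This edge has length $h_i-o_{i-1}$. Join every other item of $S$ to $r$, at length $h_i$. The result is a connected graph containing $r$, with length equal to the size of $S$. Return a spanning tree of each of these graphs. ∎

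### Proof of Theorem 2(b)

Let $T_j$ be the branches at $r$ of an optimal solution, each including its depot edge. Put $\ell=\frac1Q\sum_vq_v\rho_v$. Each branch has demand at most $Q$, so
$$\ell\le\sum_j\max_{v\in T_j}\rho_v\le\mathrm{OPT}.$$
Apply Lemma 10 with $d=c$, and shortcut. This gives paths from $r$ that partition the clients and have total length at most $2\,\mathrm{OPT}-\ell$.

We finish by classical tour partitioning, as in [AG]. Lay out the clients, path after path, as consecutive half-open intervals of lengths $q_v$. Choose $s$ uniformly in $[0,Q)$. Call a client *hit* if its interval meets $s+Q\mathbb Z$. This has probability $q_v/Q$.

*Unit demands.* Replace the edge entering each hit client $v$ by $rv$. Every $Q$-th client is hit, so the resulting tree is feasible. The expected increase in length is at most $\ell$, for a total of at most $2\,\mathrm{OPT}$.

*Arbitrary demands.* Make the same replacement. Also, if a hit client $v$ has a successor $v'$ on its path that is not hit, replace $vv'$ by $rv'$. This adds at most another $\rho_v$. Hit clients now form singleton branches. Every other branch is a run of clients that are not hit, so its demand is at most $Q$. The expected length is at most
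$$2\,\mathrm{OPT}-\ell+2\ell\le3\,\mathrm{OPT}.$$

In both cases there are only $O(N)$ different outcomes, and we return the best. ∎
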